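\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[toc,page]{appendix}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dm}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Singular minimizers for the Thermal Insulation problem}
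\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In every sufficiently large dimension, we construct a local minimizer of the thermal insulation problem with an isolated singular point at which the temperature is exactly $\frac12$-H\"older and the free boundary is tangent to a cone that is not minimal. Hence the basic energy bound is optimal, and the problem has singularities that do not come from minimal surfaces. The same cone is a global minimizer of the Mumford-Shah functional. We also show that in every dimension $n\geq8$, the gradient can be unbounded and the singular part can have dimension $n-8$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be a body kept at temperature $1$. In its relaxed form, the thermal insulation problem asks for a minimizer of
\begin{equation}\label{eq_F}
\FF(u):=\int|\nabla u|^2\dm\LL^n+\int_{J_u}(\overline u^2+\underline u^2)\dm\HH^{n-1}+\LL^n(\{u>0\})
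\end{equation}
in the class of $\SBV$ functions equal to $1$ on $\Omega$. The insulator is the set $\{u>0\}$, and the free boundary $K$ is the closure of the jump set.

Minimizers were constructed by Bucur--Luckhaus~\cite{BL} and Caffarelli--Kriventsov~\cite{CK}. Removing a small ball from the insulator shows that, away from $\Omega$,
\begin{equation}\label{eq_basic}
\omega_2(x,r):=r^{1-n}\int_{B(x,r)}|\nabla u|^2\dm\LL^n\leq C,
\end{equation}
which is the scaling of a $\frac12$-H\"older function. Kriventsov~\cite{Kr} proved that $K$ is regular wherever it is flat. Labourie and Milakis~\cite{LM} proved that $|\nabla u|^2\in L^p_\loc$ for some $p>1$, and that for any such $p$ the singular part $\Sigma$ of $K$ satisfies
\begin{equation}\label{eq_dim}
\dim_\HH(\Sigma)\leq\max\{n-p,\,n-8\}.
\end{equation}
The two terms in (\ref{eq_dim}) correspond to two kinds of singular points. Where $\omega_2(x,r)\to0$, the blow-ups of $K$ minimize area, and this gives $n-8$. The term $n-p$ accounts for the points where the Dirichlet energy survives in the blow-up. The central question left by these works is whether points of the second kind exist. If not, the free boundary would have only the singularities of an area-minimizing hypersurface, and one could hope for $p=\infty$. This is what is expected in the plane~\cite{CK,LM}. Caffarelli and Kriventsov mention that the blow-up problem has singular \emph{stationary} cones in higher dimensions, but to our knowledge no \emph{minimizer} with a singular point of either kind was known.

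The main goal of this article is to prove that points of the second kind exist in all large dimensions (Theorem~\ref{thm_main}). We construct a local minimizer with $\Sigma=\{0\}$ and $\lim_{r\to0}\omega_2(0,r)>0$, whose free boundary is tangent at $0$ to a cone of non-zero mean curvature. Thus the exponent in (\ref{eq_basic}) cannot be improved. We also construct singular points of the first kind in every dimension $n\geq8$, with $\dim_\HH(\Sigma)=n-8$ and $|\nabla u|^2\notin L^{13}_\loc$ (Theorem~\ref{thm_eight}). In particular, the optimal exponent in~\cite{LM} is finite from dimension $8$ on.

The cone of Theorem~\ref{thm_main} is also a global minimizer of the Mumford-Shah functional (Theorem~\ref{thm_MS}). In the plane, David and L\'eger~\cite{DL} proved that a global minimizer whose singular set disconnects the space is locally constant, and the planar classification has recently been completed~\cite{Dea,OA}. In higher dimensions, Lemenant~\cite{Le} showed that a global minimizer whose singular set is a smooth enough cone is $\frac12$-homogeneous up to constants. Our example shows that a cone with an isolated singularity can carry a non-constant function, and that the theorem of David and L\'eger fails in high dimension.

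The proof has three parts. First, we look for a critical cone in $\R^2\times\R^{n-2}$ which is invariant under the rotations of the second factor. As $n\to\infty$, the equations become those of a self-shrinking plane curve, forced by an Ornstein--Uhlenbeck eigenfunction in its exterior (see~\cite{Dav} for such high-dimensional limits). The key observation is that the unit circle, which corresponds to the Lawson cone over $\Sph^1\times\Sph^{n-3}$, has an exterior Neumann eigenvalue \emph{below} the critical value $\frac12$. We switch on the forcing and show by degree theory that this eigenvalue reaches $\frac12$. Second, we prove that the cone minimizes. At the scale $|x|/n$ it is almost flat, whereas the radial vector field has a divergence of order one. Lawlor's criterion for minimal cones~\cite{La} rests on the same effect. We combine it with the calibrations of Alberti, Bouchitt\'e and Dal Maso~\cite{ABD}, which were adapted to (\ref{eq_F}) in~\cite{LM2}, and with the sub-calibrations of De Philippis and Paolini~\cite{DP}. Third, since (\ref{eq_F}) is not scale invariant, we correct the cone by higher order terms, as Caffarelli, Hardt and Simon~\cite{CHS} did for minimal cones.

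\section{Generalities about minimizers and cones}

\subsection{Definitions}

\textbf{Notations}. We use the notation of~\cite{AFP} for $\SBV$ functions. On $J_u$, the traces are $\underline u<\overline u$ and the normal $\nu_u$ points to the side of $\overline u$. Given a ball $B$ centered at $0$, we write $B^*:=B\setminus\{0\}$. We treat $\FF$ together with the Mumford-Shah functional $\MM$ by setting, for a Borel set $O$,
\[
\EE(u,O):=\int_O\big(|\nabla u|^2+\Lambda\one_{\{u>0\}}\big)\dm\LL^n+\int_{J_u\cap O}j(\overline u,\underline u)\dm\HH^{n-1}.
\]
We have $\EE=\FF$ when $j(t,t')=t^2+t'^2$ and $\Lambda=1$, and $\EE=\MM$ when $j=1$ and $\Lambda=0$.

\begin{defi}
Let $X\subset\R^n$ be open. A function $u\in\SBV_\loc(X)$ \emph{minimizes $\EE$ in $X$} if $\EE(u,\overline B)\leq\EE(w,\overline B)$ for every ball $\overline B\subset X$ and every $w\in\SBV_\loc(X)$ equal to $u$ outside $\overline B$. As in~\cite[Definition 2.1]{LM}, a \emph{local minimizer} is a function which minimizes $\FF$ and takes its values in $\{0\}\cup[\delta,\delta^{-1}]$, where $\delta\in(0,1)$ is fixed.
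\end{defi}

The singular part $\Sigma$ is the set of points near which $K$ is not the union of two ordered, possibly equal, $C^{1,\alpha}$ graphs~\cite[Definition 2.5]{LM}. At a point of $K\setminus\Sigma$, the tangent cone of $K$ is a hyperplane.

\begin{defi}\label{defi_cone}
Let $A\subset\R^n\setminus\{0\}$ be the open cone over a smooth domain $D\subsetneq\Sph^{n-1}$. We set $\Gamma:=\partial A\setminus\{0\}$, we denote by $\nu$ the outer normal of $A$, and we set $H:=\dv_\Gamma\nu$. Let $v\in C^\infty(A\cup\Gamma)$ be $\frac12$-homogeneous. We say that $(A,v)$ is a \emph{critical cone} if
\begin{equation}\label{eq_cone}
\Delta v=0\ \text{ in }A,\qquad\partial_\nu v=0\ \text{ and }\ H+|\nabla v|^2=0\ \text{ on }\Gamma.
\end{equation}
We always extend $v$ to a smooth $\frac12$-homogeneous function on $\R^n\setminus\{0\}$.
\end{defi}

\begin{defi}\label{defi_robin}
A \emph{Robin solution tangent to $(A,v)$} is a pair $(\Psi,U)$ with the following properties. The map $\Psi$ is a $C^3$ diffeomorphism between punctured neighborhoods of $0$, the function $U$ is $C^3$ on the image of $\Psi$, and for $0\leq i\leq3$,
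\begin{equation}\label{eq_tangent}
\lim_{x\to0}\Big(|x|^{i-1}|\nabla^i(\Psi-\mathrm{id})|+|x|^{i-\frac12}|\nabla^i(U\circ\Psi-1-v)|\Big)=0.
\end{equation}
Moreover, $\Delta U=0$ in $A':=\Psi(A)$, and on $\Gamma':=\Psi(\Gamma)$ we have
\begin{equation}\label{eq_robin}
\partial_{\nu'}U+U=0,\qquad|\nabla U|^2+U^2(H'-2)+1=0,
\end{equation}
where $\nu'$ is the outer normal of $A'$ and $H':=\dv_{\Gamma'}\nu'$.
\end{defi}

These are the Euler--Lagrange equations of $\FF$ for $U\one_{A'}$. We show in Appendix~\ref{appendix} that every critical cone has a tangent Robin solution.

\subsection{Calibrations}

Given a vector field $\xi(x,t)\in\R^n$ depending on $x\in\R^n$ and $t\in\R$, we set
\[
G_\xi:=\dv_x\xi-\tfrac14|\partial_t\xi|^2.
\]
The next lemma is a form of the calibration criterion of~\cite{ABD}.

\begin{lem}\label{lem_calibration}
Let $B$ be a ball centered at $0$ and let $u\in\SBV(B)$ be bounded and non-negative, with $\EE(u,B)<\infty$. Let $\xi\in C^1(B^*\times\R;\R^n)$ be bounded. We assume that
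\begin{enumerate}[label=(\roman*)]
\item $|\xi(x,t)-\xi(x,t')|\leq j(t,t')$ for all $x,t,t'$;
\item $(\xi(x,\overline u)-\xi(x,\underline u))\cdot\nu_u=-j(\overline u,\underline u)$ $\HH^{n-1}$-a.e.\ on $J_u$;
\item for a.e.\ $x$, we have $\partial_t\xi(x,u(x))=-2\nabla u(x)$ and the function $t\mapsto G_\xi(x,t)+\Lambda\one_{\{t>0\}}$ is minimal at $t=u(x)$.
\end{enumerate}
Then $u$ minimizes $\EE$ in $B$, and $(x,z)\mapsto u(x)$ minimizes $\EE$ in $B\times\R^k$ for every $k$.
\end{lem}

\begin{proof}
Let $w$ be a competitor of finite energy. By truncation, we can assume $0\leq w\leq\sup u$. We set $V_w:=\xi(\cdot,w)$. By the chain rule~\cite[Theorem 3.96]{AFP}, $\dv V_w$ is a measure in $B^*$. It has density $\dv_x\xi+\partial_t\xi\cdot\nabla w$ with respect to $\LL^n$, and its singular part has density $(\xi(\cdot,\overline w)-\xi(\cdot,\underline w))\cdot\nu_w$ with respect to $\HH^{n-1}$ on $J_w$. Using (i) and $|\nabla w|^2+\partial_t\xi\cdot\nabla w\geq-\frac14|\partial_t\xi|^2$, and then (ii) and (iii), we obtain in $B^*$
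\begin{align*}
\EE(w,\cdot)+\dv V_w&\geq\big(G_\xi(\cdot,w)+\Lambda\one_{\{w>0\}}\big)\LL^n\\
&\geq\big(G_\xi(\cdot,u)+\Lambda\one_{\{u>0\}}\big)\LL^n=\EE(u,\cdot)+\dv V_u.
\end{align*}
The field $V_w-V_u$ is bounded and vanishes near $\partial B$. We integrate against a cut-off function $\chi_r$ equal to $0$ on $B(0,r)$ and to $1$ outside $B(0,2r)$. Since $\int|\nabla\chi_r|\to0$, we conclude by letting $r\to0$. In $B\times\R^k$, the same proof applies to the field $(\xi,0)$.
\end{proof}

\section{A critical cone which is not minimal}\label{section_cone}

In this section, $n=m+3$ and $\e=1/m$. We write $x=(x',x'')\in\R^2\times\R^{m+1}$ and
\[
y:=\sqrt m\,\frac{x'}{|x''|}\in\R^2.
\]
To a compact convex set $E\subset\R^2$ with $0$ in its interior, we associate the open cone $A_E:=\{x\mid\sqrt m\,x'\notin|x''|E\}$.

\begin{prop}\label{prop_cone}
For every large $m$, there exist a smooth convex body $E_m=-E_m$ and a function $W_m\not\equiv0$ such that
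\[
A:=A_{E_m},\qquad v(x):=m^{-\frac14}|x|^{\frac12}W_m(y)
\]
form a critical cone. The curvature of $\partial E_m$ lies between two positive constants independent of $m$. For every $k$, the curves $\partial E_m$ are bounded in $C^k$, and the functions $W_m$ are bounded in $C^k$ on bounded subsets of $\R^2\setminus E_m$, independently of $m$.
\end{prop}

\subsection{Reduction to a planar problem}

Let $\mathcal X$ be the Banach space of even, $\pi$-periodic functions of class $C^{0,1/2}$. A positive $R\in\mathcal X$ determines a convex body $E$, symmetric in both axes, whose boundary has radius of curvature $R(\vartheta)$ at the point $y(\vartheta)$ with outer normal $N=(\cos\vartheta,\sin\vartheta)$. The support function $h=y\cdot N$ is the $\pi$-periodic solution of $h''+h=R$. We have $h\geq\min R$, because $h-\min R$ is the support function of a symmetric convex set.

We set $\varrho:=1+\e|y|^2$, $\gamma_\e:=\varrho^{-(m+3)/2}$ and
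\[
|\nabla W|_\e^2:=\varrho\,\big(|\nabla W|^2+\e(y\cdot\nabla W)^2\big).
\]
For functions of $y$ on $\Sph^{n-1}$, the surface measure is a multiple of $\gamma_\e\dm y$ and the squared gradient is $m|\nabla W|_\e^2$. We also allow $\e=0$, with $\gamma_0:=e^{-|y|^2/2}$. We define
\begin{equation}\label{eq_mu}
\mu_\e(R):=\min\Big\{\int_{\R^2\setminus E}|\nabla W|_\e^2\,\gamma_\e\ \Big|\ W\text{ is odd in }y_1,\ \int_{\R^2\setminus E}W^2\gamma_\e=1\Big\}.
\end{equation}
Functions with bounded support are dense in this class. For $\e>0$, the minimum is attained by Rellich's theorem on the sphere. To control the mass at infinity when $\e=0$ or $\e\to0$, we integrate $W^2$ against the identity $\dv(y\gamma_\e)=(2-(1+3\e)|y|^2/\varrho)\gamma_\e$. This gives, for $W\in C^1_c(\R^2)$,
\begin{equation}\label{eq_tight}
\int\frac{|y|^2}{\varrho}W^2\gamma_\e\leq4\int\big(W^2+\varrho|\nabla W|^2\big)\gamma_\e.
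\end{equation}
Applying (\ref{eq_tight}) after a cut-off near $E$, we see that the minimum is also attained for $\e=0$. As usual for a first eigenfunction, there is a unique minimizer $W$ which is positive in $\{y_1>0\}\setminus E$. It is even in $y_2$.

For $\e>0$, the function $W(y)$ is a Neumann eigenfunction of $A_E\cap\Sph^{n-1}$ with eigenvalue $m\mu_\e(R)$. Given $a>0$, the function $v=\sqrt a\,m^{-1/4}|x|^{1/2}W(y)$ is therefore harmonic if and only if $m\mu_\e(R)=\frac12(n-\frac32)$, that is,
\begin{equation}\label{eq_half}
\mu_\e(R)=\tfrac12+\tfrac34\e.
\end{equation}
We have
\[
|\nabla v|^2=\frac{\sqrt m}{|x|}\,a\,\Phi,\qquad\Phi:=|\nabla W|_\e^2+\frac\e4W^2.
\]
In the variables $(x',|x''|)$, the surface $\Gamma$ is the cone generated by the curve $(\sqrt\e\,y(\vartheta),1)$, and $-\nu=(N,-\sqrt\e\,h)/\sqrt{1+\e h^2}$. Setting $b:=(\varrho/(1+\e h^2))^{1/2}$, one finds that the eigenvalues of $-\nabla_\Gamma\nu$ are
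\begin{equation}\label{eq_curvatures}
0,\qquad\frac{\sqrt m\,b^3}{|x|R},\qquad-\frac{bh}{\sqrt m\,|x|}\quad(m\text{ times}).
\end{equation}
The last equation of (\ref{eq_cone}) thus reads $b^3/R-bh=a\Phi$, or
\begin{equation}\label{eq_fixed}
R=T_\e(R,a):=\frac{b^3}{bh+a\Phi},
\end{equation}
where the right-hand side is evaluated at $y(\vartheta)$. We have to solve (\ref{eq_half}) and (\ref{eq_fixed}) for $(R,a)$. When $\e=0$, equation (\ref{eq_fixed}) becomes
\begin{equation}\label{eq_limit}
\frac1R=h+a|\nabla W|^2\quad\text{on }\partial E.
\end{equation}

The main step is the following estimate, which is proved in Section~\ref{section_apriori}.

\begin{lem}[A priori estimate]\label{lem_apriori}
There exists $M>1$ such that every solution $(R,a)$ of (\ref{eq_limit}) with $R\in\mathcal X$ positive, $a\geq0$ and $\mu_0(R)\leq\frac12$ satisfies $a<M$ and
\[
R\in\OO:=\{R\in\mathcal X\mid\|R\|_{\mathcal X}<M,\ \min R>M^{-1}\}.
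\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop_cone}]
We start with the continuity properties of $\mu_\e$ and $T_\e$. Let $R_k\in\overline\OO$ converge uniformly to $R$, and let $\e_k\to\e$, where $(\e_k)$ is constant or $\e=0$. The boundaries are bounded in $C^{2,1/2}$ and converge in $C^2$. Testing (\ref{eq_mu}) with restrictions of functions of $C_c^\infty(\R^2)$, we get $\limsup\mu_{\e_k}(R_k)\leq\mu_\e(R)$. By the Schauder estimates, the eigenfunctions are bounded in $C^{2,1/2}$ on bounded sets, up to the boundary. They lose no mass at infinity, by Rellich's theorem if $\e>0$ and by (\ref{eq_tight}) if $\e=0$. Hence every limit is the normalized minimizer for $(R,\e)$, and the eigenvalues converge. It follows that $\mu_\e$ and $T_\e\colon\overline\OO\times[0,M]\to\mathcal X$ are continuous, that the maps $T_\e$ take their values in a fixed bounded subset of $C^{1,1/2}$ (so they are compact), and that $\mu_\e\to\mu_0$ and $T_\e\to T_0$ uniformly as $\e\to0$.

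Next, we consider the case $\e=a=0$. Then (\ref{eq_limit}) says that $\partial E$ is a closed embedded self-shrinking curve, so $R=1$ by the theorem of Abresch and Langer~\cite{AL}. The differential of $R\mapsto R-1/h$ at $R=1$ sends $\dot R$ to $\dot h''+2\dot h$. It is invertible on $\pi$-periodic functions, so this fixed point has Leray--Schauder index $\pm1$. Testing (\ref{eq_mu}) with a multiple of $y_1/|y|$, we obtain the crucial inequality
\begin{equation}\label{eq_crucial}
\mu_0(1)\leq\frac{\int_1^\infty r^{-1}e^{-r^2/2}\dm r}{\int_1^\infty re^{-r^2/2}\dm r}=\frac{\sqrt e}2\int_{1/2}^\infty\frac{e^{-s}}s\dm s=0.461\ldots<\frac12.
\end{equation}
We fix a small open ball $\mathcal B$ of $\mathcal X$ centered at $1$, with $\overline{\mathcal B}\subset\OO$ and $\sup_{\overline{\mathcal B}}\mu_0<\frac12$.

We now introduce the bounded open set
\[
\mathcal U_\e:=\{R\in\OO\mid\mu_\e(R)<\tfrac12+\tfrac34\e\}.
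\]
For small $\e$, we have $\overline{\mathcal B}\subset\mathcal U_\e$, and all the fixed points of $T_\e(\cdot,0)$ in $\overline\OO$ belong to $\mathcal B$. Thus $\mathrm{id}-T_\e(\cdot,0)$ has degree $\pm1$ in $\mathcal U_\e$. For small $\e$ again, (\ref{eq_fixed}) has no solution in $\overline{\mathcal U_\e}\times[0,M]$ with $a=M$ or $R\in\partial\OO$, since a limit of such solutions would contradict Lemma~\ref{lem_apriori}. In particular, the degree is $0$ for $a=M$. By homotopy invariance, (\ref{eq_fixed}) has a solution with $0<a<M$ and $R\in\partial\mathcal U_\e\setminus\partial\OO$. Such an $R$ satisfies (\ref{eq_half}).

We take $E_m:=E$ and $W_m:=\sqrt a\,W$. If $R$ is bounded in $C^{k,1/2}$, the Schauder estimates bound $W$ locally in $C^{k+2,1/2}$, and then (\ref{eq_fixed}) bounds $R$ in $C^{k+1,1/2}$. This gives the uniform estimates by induction.
\end{proof}

\subsection{The a priori estimate}\label{section_apriori}

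The difficulty is to prevent $E$ from collapsing to a crack.

\begin{proof}[Proof of Lemma~\ref{lem_apriori}]
We take a sequence of solutions $(R_k,a_k)$ with $\mu_0(R_k)\leq\frac12$, and we prove uniform bounds along a subsequence. We drop the index $k$ when there is no ambiguity. The constants $C$ do not depend on $k$. We denote by $L_1,L_2$ the half-widths of $E$ along the axes.

\emph{Step 1: $L_1,L_2\leq\pi/2$ and $L_2\geq C^{-1}$.} The upper half of $\partial E$ is the graph of an even, concave, positive function $f$ on $(-L_1,L_1)$. The inequality $1/R\geq h$ gives
\[
-f''\geq(1+f'^2)(f-y_1f')\geq f.
\]
By Sturm's comparison theorem, $L_1\leq\pi/2$. The same argument applies to $L_2$.

The Gaussian Poincar\'e inequality on horizontal lines gives $\int_{\{|y_2|>L_2\}}W^2\gamma_0\leq\mu_0(R)\leq\frac12$. If $y\notin E$ and $0\leq y_2\leq L_2$, the vertical half-line above $y$ does not meet $E$, so
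\[
(W^2\gamma_0)(y)\leq C\int_{y_2}^{y_2+1}\big((W^2+|\nabla W|^2)\gamma_0\big)(y_1,s)\dm s.
\]
Integrating over the strip, we get $\frac12\leq\int_{\{|y_2|\leq L_2\}\setminus E}W^2\gamma_0\leq CL_2$.

\emph{Step 2: conformal coordinates.} Let $\varphi(z)=cz+O(1/z)$, with $c>0$, be the conformal map from $\{|z|>1\}$ onto $\R^2\setminus E$. It commutes with both reflections, and it is $C^2$ up to the boundary with $\varphi'\neq0$. The capacity $c$ is comparable to the diameter of $E$, so $C^{-1}\leq c\leq C$. The normal angle $\vartheta(t)$ at $\varphi(e^{it})$ is increasing, with $\vartheta(0)=0$ and $\vartheta(\pi)=\pi$, and $\arg\varphi'(e^{it})=\vartheta(t)-t$. This yields the Schwarz--Christoffel formula
\begin{equation}\label{eq_SC}
\log\frac{\varphi'(z)}c=\frac1\pi\int_0^{2\pi}\log\Big(1-\frac{e^{is}}z\Big)\vartheta'(s)\dm s.
\end{equation}
In particular, $|\varphi'|\leq4c$. The function $V:=W\circ\varphi$ satisfies the Neumann condition on the unit circle and
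\[
\Delta V-\tfrac12\nabla|\varphi|^2\cdot\nabla V+\mu_0(R)|\varphi'|^2V=0.
\]
On each annulus $\{1\leq|z|\leq r\}$, the coefficients and the Dirichlet integral of $V$ are uniformly bounded, and $V$ has mean zero. Hence $V$ is bounded there in $W^{2,q}$ for all $q<\infty$, and so in $C^{1,1/2}$. We denote by $V_t$ the derivative of $V(e^{it})$. Equation (\ref{eq_limit}) becomes
\begin{equation}\label{eq_theta}
\vartheta'=h|\varphi'|+a\frac{V_t^2}{|\varphi'|}.
\end{equation}

We extract a subsequence such that $\varphi_k\to\varphi_\infty$ uniformly and $V_k\to V_\infty$ in $C^1$ on these annuli, and such that $\vartheta_k'\dm t$ converges weakly to a measure $\omega$ of mass $2\pi$. By (\ref{eq_tight}), $V_\infty\not\equiv0$. After reflection across the unit circle, $V_\infty$ solves an equation with bounded coefficients near $z=i$. It is non-negative in the right half-plane and vanishes on the imaginary axis. The strong maximum principle and the Hopf lemma give
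\begin{equation}\label{eq_hopf}
(V_\infty)_t\neq0\quad\text{at }t=\pi/2.
\end{equation}
Integrating (\ref{eq_theta}), we have
\begin{equation}\label{eq_total}
a\int_0^{2\pi}\frac{V_t^2}{|\varphi'|}\dm t\leq2\pi.
\end{equation}
Together with (\ref{eq_hopf}) and $|\varphi'|\leq4c$, this shows that $(a_k)$ is bounded.

\emph{Step 3: every atom of $\omega$ has mass less than $\pi$.} Otherwise, by symmetry, $\omega$ is $\pi(\delta_0+\delta_\pi)$ or $\pi(\delta_{\pi/2}+\delta_{-\pi/2})$. In the first case, (\ref{eq_SC}) gives $\varphi_\infty=c_\infty(z+1/z)$, so $L_2=|\varphi(i)|\to0$. This contradicts Step 1.

In the second case, $\varphi_\infty=c_\infty(z-1/z)$, so $L_1\to0$. By (\ref{eq_SC}), $\log|\varphi_k'(e^{it})|$ converges in $L^1$, and almost everywhere along a subsequence, to $\log(2c_\infty|\cos t|)$. By (\ref{eq_hopf}) and Fatou's lemma, the integral in (\ref{eq_total}) tends to $+\infty$. Therefore $a_k\to0$.

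We contradict this by a balance of vertical forces. The imaginary part of $1/(z\varphi'(z))=1/(cz)+O(z^{-3})$ on the unit circle is the odd function $-\sin\vartheta/|\varphi'|$. Its first Fourier coefficient gives
\[
\int_0^\pi\frac{\sin\vartheta}{|\varphi'|}\sin t\dm t=\frac\pi{2c}.
\]
By symmetry, $V_t$ vanishes at $t=0$ and $t=\pi$. As it is bounded in $C^{0,1/2}$, we have $V_t^2\leq C\sin t$ on $[0,\pi]$. We multiply (\ref{eq_theta}) by $\sin\vartheta\geq0$ and integrate over $[0,\pi]$. Since $\int_0^\pi|\varphi'|\sin\vartheta\dm t=2L_1$, we obtain
\[
2\leq2L_1\max h+Ca.
\]
This is impossible, as the right-hand side tends to $0$.

\emph{Step 4: conclusion.} By Step 3, there exist $\lambda<1$ and $r>0$ such that, for large $k$, every arc $I$ of length $2r$ satisfies $\int_I\vartheta'\leq\lambda\pi$. We fix $1<q<1/\lambda$. For $t$ in the middle half of $I$, formula (\ref{eq_SC}) and Jensen's inequality give
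\[
|\varphi'(e^{it})|^{-q}\leq C\Big(\int_I\vartheta'\Big)^{-1}\int_I|e^{it}-e^{is}|^{-q\lambda}\,\vartheta'(s)\dm s.
\]
Hence $1/|\varphi'|$ is bounded in $L^q$, and so is $\vartheta'$ by (\ref{eq_theta}). By (\ref{eq_SC}) and H\"older's inequality, $\log|\varphi'|$ is bounded. Then
\begin{equation}\label{eq_R}
\frac1R=h+a\frac{V_t^2}{|\varphi'|^2}
\end{equation}
is bounded. It follows that $h\geq\min R\geq C^{-1}$ and $R\leq1/h\leq C$. Thus $\vartheta'=|\varphi'|/R$ is bounded from above and below, and (\ref{eq_SC}) bounds $\log|\varphi'|$ in $C^{0,1/2}$. Finally, (\ref{eq_R}) bounds $R$ in $\mathcal X$.
\end{proof}

\section{A minimality criterion}

\textbf{Notations}. From now on, $n\geq8$. We set
\[
Z:=\frac x{|x|},\qquad\ell:=\frac{|x|}{n-1},
\]
so that $\ell\dv Z=1$ and $|\nabla\ell|\leq\frac17$. Given a critical cone, we set $s:=\dist(x,\Gamma)/|x|$. The letter $\kappa$ stands for a small absolute constant, which is fixed by the proofs of this section.

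\begin{defi}\label{defi_strict}
A critical cone $(A,v)$ is \emph{strictly calibrated} if there exist $c>0$, an extension of $v$, and a nowhere vanishing, $0$-homogeneous field $\zeta\in C^{1,1}_\loc(\R^n\setminus\{0\};\R^n)$ equal to $\nu$ on $\Gamma$, such that the functions
\[
g:=\ell(\dv\zeta+|\nabla v|^2),\qquad P:=\ell^{3/2}\Delta v,\qquad Q:=\ell^{1/2}\zeta\cdot\nabla v
\]
satisfy
\begin{enumerate}[label=(\roman*)]
\item $1-|\zeta|^2\geq cs^2$ and $|Q|\leq\kappa\sqrt{1-|\zeta|^2}$;
\item $g\leq-cs$ in $A$ and $g\geq cs+2|P|$ outside $A$;
\item $\ell^{1/2}|\nabla v|\leq\kappa$ and $|P|\leq\kappa$.
\end{enumerate}
\end{defi}

Note that $g$, $P$ and $Q$ vanish on $\Gamma$, and that $P=0$ in $A$.

\begin{prop}\label{prop_criterion}
Let $(A,v)$ be a strictly calibrated cone and let $(\Psi,U)$ be a Robin solution tangent to it. In a small ball $B$ centered at $0$, the function $U\one_{A'}$ is a local minimizer and the function $(1+v)\one_A$ minimizes $\MM$. The same holds in $B\times\R^k$.
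\end{prop}

The calibrations are built from one elementary block. Let $S\in C^{1,1}(\R)$ be the odd function defined by
\begin{equation}\label{eq_S}
S(\sigma)=\sin(\sigma/8)\ \text{ for }0\leq\sigma\leq4\pi,\qquad S(\sigma)=1\ \text{ for }\sigma\geq4\pi,
\end{equation}
and let $\theta:=S^2$. We fix $\eta\in C_c^\infty((-1,1))$ with $|\eta|\leq1$ and $\eta(\sigma)=\sigma$ near $0$. In this section, $C$ is an absolute constant. We have
\begin{equation}\label{eq_profiles}
\theta'^2\leq\tfrac1{16}\theta,\qquad0\leq\sigma\theta'\leq2\theta,\qquad\eta^2+|1-\eta'|+|\sigma\eta'-\eta|\leq C\theta.
\end{equation}
For $0\leq\beta\leq1$, we also have
\begin{equation}\label{eq_mean}
|\eta|\sqrt\beta\leq C\max\{\beta,\theta\}\leq C\big((1-\theta)\beta+\theta\big).
\end{equation}

\begin{lem}\label{lem_block}
Let $w\in C^2(B^*)$, $Y\in C^1(B^*;\R^n)$ and $f:=\ell^{1/2}\nabla w$. We assume $|Y|\leq\frac76$ and $|f|\leq2\kappa$. With $\sigma:=\ell^{-1/2}(t-w(x))$, we define
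\[
\xi=\xi[w,Y]:=(1-\theta(\sigma))\,Y+\tfrac13\theta(\sigma)\,Z-2\eta(\sigma)\,f
\]
and $g_0:=\ell(\dv Y+|\nabla w|^2)$. Then $\xi=\frac13Z$ for $|\sigma|\geq4\pi$. At $t=w(x)$, we have $\xi=Y$, $\partial_t\xi=-2\nabla w$ and $\ell G_\xi=g_0$. For all $t$,
\begin{align}
\ell G_\xi&\geq(1-\theta)g_0+\tfrac1{20}\theta-2\ell^{3/2}|\Delta w|,\label{eq_block1}\\
|\xi|^2&\leq(1-\theta)|Y|^2+\tfrac18\theta-4\eta\,Y\cdot f.\label{eq_block2}
\end{align}
\end{lem}

\begin{proof}
We set $N:=\frac13Z-Y$, so that $\xi=Y+\theta N-2\eta f$ and $|N|\leq\frac32$. We have
\begin{align*}
\ell^{1/2}\partial_t\xi&=\theta'N-2\eta'f,&\ell\nabla_x\sigma&=-f-\tfrac12\sigma\nabla\ell,\\
\ell\dv f&=\ell^{3/2}\Delta w+\tfrac12f\cdot\nabla\ell,&\ell\dv N&=\tfrac13-g_0+|f|^2.
\end{align*}
Completing the square, we obtain
\begin{multline*}
\ell G_\xi=(1-\theta)g_0+\theta\big(\tfrac13+|f|^2\big)-2\eta\,\ell^{3/2}\Delta w-\tfrac14\big|\theta'N+2(1-\eta')f\big|^2\\
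-\tfrac12\sigma\theta'\,N\cdot\nabla\ell+(\sigma\eta'-\eta)\,f\cdot\nabla\ell.
\end{multline*}
This gives the values at $\sigma=0$. By (\ref{eq_profiles}), the sum of the last three terms is at least $-(\frac9{256}+\frac3{14}+C\kappa)\theta$. Since $\frac13-\frac9{256}-\frac3{14}>\frac1{12}$, we get (\ref{eq_block1}) for small $\kappa$. Next,
\[
|\xi|^2\leq|Y+\theta N|^2-4\eta\,Y\cdot f+C\kappa\theta,
\]
and $|Y+\theta N|^2\leq(1-\theta)|Y|^2+\frac19\theta$ by convexity. This gives (\ref{eq_block2}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_criterion}]
We check the assumptions of Lemma~\ref{lem_calibration}. The ball $B$ is reduced several times.

\emph{The Mumford-Shah functional.} We define $\xi:=\xi[1+v,\frac12\zeta]$ for $t\geq\frac12$ and $\xi:=\xi[0,-\frac12\zeta]$ for $t\leq\frac12$. When $B$ is small, both blocks equal $\frac13Z$ near $t=\frac12$. In each of them, (\ref{eq_block2}), Definition~\ref{defi_strict}(i) and (\ref{eq_mean}) give
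\[
\tfrac14-|\xi|^2\geq\tfrac18\big((1-\theta)(1-|\zeta|^2)+\theta\big)-2\kappa|\eta|\sqrt{1-|\zeta|^2}\geq0.
\]
This proves (i). On $\Gamma$, we have $\xi(x,\overline u)-\xi(x,0)=\nu=-\nu_u$, which is (ii).

The values of $\ell G_\xi$ at $t=1+v$ and at $t=0$ are respectively
\[
g_+=\tfrac12(\ell|\nabla v|^2+g),\qquad g_-=\tfrac12(\ell|\nabla v|^2-g).
\]
Let $g_*:=\min\{g_+,g_-\}\leq\kappa$. By Definition~\ref{defi_strict}(ii), we have $g_*=g_+$ in $A$, $g_*=g_-$ outside $A$, and $g_+-2|P|\geq g_*$ everywhere. In the upper block, (\ref{eq_block1}) gives
\[
\ell G_\xi\geq(1-\theta)(g_+-2|P|)+\theta\big(\tfrac1{20}-2|P|\big)\geq g_*.
\]
In the lower block, it gives $\ell G_\xi\geq(1-\theta)g_-+\frac1{20}\theta\geq g_*$. This proves (iii).

\emph{The thermal insulation functional.} We first transport $\zeta$ to a field $e$, defined by
\[
e\circ\Psi:=|\zeta|\,\frac{(\nabla\Psi)^{-T}\zeta}{|(\nabla\Psi)^{-T}\zeta|}.
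\]
We have $|e|\leq1$ everywhere and $e=\nu'$ on $\Gamma'$. Hence $\nu'\cdot\partial_{\nu'}e=0$ and $\dv e=H'$ on $\Gamma'$. By the equations of Definition~\ref{defi_robin}, the functions
\[
\tilde g:=\ell\big(\dv(U^2e)+|\nabla U|^2+1\big),\quad\tilde P:=\ell^{3/2}\Delta U,\quad\tilde Q:=\ell^{1/2}U^2(e\cdot\nabla U+U)
\]
vanish on $\Gamma'$. Therefore $\tilde g\circ\Psi-g$, $\tilde P\circ\Psi-P$ and $\tilde Q\circ\Psi-Q$ vanish on $\Gamma$. By (\ref{eq_tangent}), their Lipschitz constants on the sphere of radius $r$ are $o(1/r)$. They are thus bounded by $o(1)\,s$ as $x\to0$. It follows from Definition~\ref{defi_strict} that, in a small ball,
\begin{equation}\label{eq_inherit}
\begin{gathered}
\tilde g\leq0=\tilde P\ \text{ in }A',\qquad\tilde g\geq2|\tilde P|\ \text{ outside }A',\\
|\tilde Q|\leq2\kappa\sqrt{1-|e|^2},\qquad\ell^{1/2}|\nabla U|\leq2\kappa,\qquad|\tilde P|\leq2\kappa.
\end{gathered}
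\end{equation}

Let $t_0:=\pi/\sqrt{12}<1$. We set $\psi(t):=\frac13\sin^2(\sqrt3\,t)$ for $0\leq t\leq t_0$ and $\psi(t):=0$ for $t\leq0$. We define
\[
\xi:=\xi[U,U^2e]\ \text{ for }t\geq t_0,\qquad\xi:=\psi(t)Z\ \text{ for }t\leq t_0.
\]
Since $U\to1$ and $\ell\to0$ at the origin, the layer $\{|\sigma|\leq4\pi\}$ lies above $t_0$ when $B$ is small, and $\xi$ is $C^1$.

We claim that $|\xi|\leq t^2$. This is clear outside the layer. In the layer, we have $t^4\geq U^4+4U^3\ell^{1/2}\sigma$ by convexity. Since $U^2e\cdot f=\tilde Q-\ell^{1/2}U^3$, inequality (\ref{eq_block2}) gives
\[
t^4-|\xi|^2\geq U^4(1-\theta)(1-|e|^2)+\big(U^4-\tfrac18\big)\theta-4|\eta\tilde Q|-4U^3\ell^{1/2}|\sigma-\eta|.
\]
As $|\sigma-\eta|\leq C\theta$ in the layer, the right-hand side is non-negative in a small ball, by (\ref{eq_inherit}) and (\ref{eq_mean}). The claim implies (i). On $\Gamma'$, we have $\xi(x,U)=U^2\nu'$ and $\xi(x,0)=0$, which is (ii).

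It remains to check (iii). The identity $\partial_t\xi(x,u)=-2\nabla u$ holds by construction. The function $\ell(G_\xi+\one_{\{t>0\}})$ equals $\tilde g$ at $t=U$ and $0$ at $t=0$. By (\ref{eq_inherit}), its value at $t=u(x)$ is $\min\{\tilde g,0\}$. For $t\leq t_0$, we have $\psi'^2\leq4\psi$ and thus $G_\xi\geq(\ell^{-1}-1)\psi\geq0$. For $t\geq t_0$, (\ref{eq_block1}) and (\ref{eq_inherit}) give
\[
\ell(G_\xi+1)\geq(1-\theta)(\tilde g-2|\tilde P|)+\theta\big(\tfrac1{20}-2|\tilde P|\big)\geq\min\{\tilde g,0\}.
\]
Finally, $\delta\leq U\leq\delta^{-1}$ in a small ball.
\end{proof}

\section{Optimality of the energy bound}

\begin{thm}\label{thm_main}
There exists $n_0$ such that for every $n\geq n_0$, there is a local minimizer $u$ in a ball $B\subset\R^n$ centered at $0$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $\Sigma=\{0\}$ and $\lim_{r\to0}\omega_2(0,r)>0$.
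\item The restriction of $u$ to $\{u>0\}$ is $C^{0,1/2}$, and it is not $C^{0,\alpha}$ near $0$ for any $\alpha>\frac12$. We have $|\nabla u|^2\in L^p_\loc(B)$ if and only if $p<n$.
\item As $r\to0$, the sets $r^{-1}K$ converge to a cone which is smooth outside $0$ and whose mean curvature is not identically zero.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm_MS}
For $n\geq n_0$, let $(A,v)$ be the cone of Proposition~\ref{prop_cone}. Then $(1+v)\one_A$ minimizes the Mumford-Shah functional in a ball centered at $0$. Its blow-up $(v\one_A,\partial A)$ is a global minimizer in the sense of Bonnet. The set $\partial A$ is smooth outside $0$ and disconnects $\R^n$, and $v$ is not locally constant.
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm_main} and~\ref{thm_MS}]
By Lemma~\ref{lem_strict} below, the cone $(A,v)$ of Proposition~\ref{prop_cone} is strictly calibrated when $n$ is large. Proposition~\ref{prop_robin} provides a Robin solution tangent to it, and Proposition~\ref{prop_criterion} gives the minimality of $u:=U\one_{A'}$ and of $(1+v)\one_A$. Blow-up limits of Mumford-Shah minimizers are global minimizers~\cite{David}, so Theorem~\ref{thm_MS} follows.

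By (\ref{eq_tangent}), $K\setminus\{0\}$ is a $C^3$ hypersurface, $r^{-1}K$ converges to $\partial A$, and
\[
\lim_{r\to0}\omega_2(0,r)=\int_{A\cap B(0,1)}|\nabla v|^2\dm\LL^n>0.
\]
Property (ii) also follows from (\ref{eq_tangent}), because $v$ is $\frac12$-homogeneous and not identically zero in $A$. By (\ref{eq_max}) below, $H=-|\nabla v|^2$ is not identically zero on $\Gamma$. In particular, $\partial A$ is not a hyperplane and $0\in\Sigma$.
\end{proof}

\begin{lem}\label{lem_strict}
For large $m$, the cone of Proposition~\ref{prop_cone} is strictly calibrated.
\end{lem}

\begin{proof}
The constants $C$ do not depend on $m$. We extend $W_m$ smoothly to $E_m$, with a uniform $C^3$ bound. This defines the extension of $v$. Where $y$ stays in a fixed bounded set, we have in operator norm
\begin{equation}\label{eq_v}
|\nabla v|\leq Cm^{1/4}|x|^{-1/2},\qquad|\nabla^2v|\leq Cm^{3/4}|x|^{-3/2}.
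\end{equation}
In $A$, the function $|\nabla v|^2$ is subharmonic and $(-1)$-homogeneous, so its restriction to $D$ satisfies $\Delta_{\Sph^{n-1}}|\nabla v|^2\geq(n-3)|\nabla v|^2\geq0$. Therefore
\begin{equation}\label{eq_max}
\max_{\overline D}|\nabla v|=\max_{\partial D}|\nabla v|,
\end{equation}
and the first bound of (\ref{eq_v}) holds everywhere. Since $\ell\leq|x|/m$, we obtain
\begin{equation}\label{eq_small}
\ell^{1/2}|\nabla v|\leq Cm^{-1/4}\quad\text{in }\R^n\setminus\{0\}.
\end{equation}

Let $d$ be the signed distance to $\Gamma$, negative in $A$. We set $\tau:=d/\ell$, so that $|\tau|=(n-1)s$, and we write $S$ for $S(\tau)$, see (\ref{eq_S}). We define
\[
\zeta:=(1-S^2)\nabla d+\tfrac12S\,Z.
\]
In the variables $(x',|x''|)$, the function $d$ is the signed distance to a convex cone of $\R^3$ whose curvature is at most $C\sqrt m/|x|$. It is therefore smooth for $s\leq C^{-1}m^{-1/2}$. For large $m$, this region contains the tube $\{|\tau|\leq4\pi\}$, outside of which $S^2=1$. Thus $\zeta$ is $C^{1,1}_\loc$, and it is $0$-homogeneous and equal to $\nu$ on $\Gamma$. In the tube, $y$ is bounded and $|\tau|\leq4\pi|S|$.

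By homogeneity, $Z\cdot\nabla d=\tau/(n-1)$ and $Z\cdot\nabla\tau=0$. Hence
\[
|\zeta|^2=(1-S^2)^2+\tfrac14S^2+(1-S^2)\frac{S\tau}{n-1},
\]
and for large $m$ we have $0<|\zeta|^2\leq1-\frac12S^2$. Using $\ell\nabla\tau=\nabla d-\tau\nabla\ell$, we also compute
\begin{equation}\label{eq_g}
g=S\Big[\tfrac12-2S'\Big(1-\frac{\tau^2}{(n-1)^2}\Big)\Big]+(1-S^2)\,\ell\big(\Delta d+|\nabla v|^2\big)+S^2\ell|\nabla v|^2.
\end{equation}
The bracket is at least $\frac14$, because $0\leq S'\leq\frac18$.

The function $\Delta d+|\nabla v|^2$ vanishes on $\Gamma$ by (\ref{eq_cone}). By (\ref{eq_curvatures}), the sum of the squares of the principal curvatures of $\Gamma$ is at most $Cm|x|^{-2}$. Together with (\ref{eq_v}), this bounds the derivative of $\Delta d+|\nabla v|^2$ along the normal segments of the tube by $Cm|x|^{-2}$. The second term of (\ref{eq_g}) is thus at most $C|S|/m$ in absolute value. The third one is at most $Cm^{-1/2}|S|$ by (\ref{eq_small}). For large $m$, we conclude that $g$ has the sign of $S$ and that $|g|\geq\frac15|S|$.

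The function $\nabla d\cdot\nabla v$ vanishes on $\Gamma$, so (\ref{eq_v}) gives $\ell^{1/2}|\nabla d\cdot\nabla v|\leq Cm^{-3/4}|\tau|$ in the tube. With (\ref{eq_small}), we obtain $|Q|\leq Cm^{-1/4}|S|$.

Finally, $m^{-3/4}|x|^{3/2}\Delta v$ is the image of $W_m$ by a second order operator in $y$, whose coefficients are locally bounded in $C^1$ independently of $m$. It vanishes outside $E_m$. Outside $A$, we thus have
\[
|P|\leq Cm^{-3/4}\dist(y,\partial E_m)\leq Cm^{-3/4}\min\{1,\sqrt m\,s\}\leq Cm^{-3/4}|S|.
\]
Since $|S|\geq C^{-1}s$, all the conditions of Definition~\ref{defi_strict} hold for large $m$.
\end{proof}

\section{Unbounded gradients from dimension eight}

\begin{thm}\label{thm_eight}
For every $n\geq8$, there exist a ball $B\subset\R^8$ centered at $0$ and a local minimizer $u$ in $B\times\R^{n-8}$ such that $\Sigma=\{0\}\times\R^{n-8}$ and $|\nabla u|^2\notin L^{13}_\loc$.
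\end{thm}

\begin{proof}
By the last assertion of Proposition~\ref{prop_criterion}, it is enough to work in $\R^8=\R^4\times\R^4$. We write $a:=|x'|$ and $b:=|x''|$. We take $A:=\{a<b\}$, whose boundary is the Simons cone, and $v:=0$.

We show that this cone is strictly calibrated, using a variant of the field of~\cite{DP}. Let
\[
e:=\frac{(a^{3/2}x',-b^{3/2}x'')}{(a^5+b^5)^{1/2}}.
\]
This is a unit field, of class $C^2$ outside $0$, equal to $\nu$ on $\Gamma$. For $a\geq b$, we have
\begin{align*}
(a^5+b^5)^{3/2}\dv e&=3\big(a^{13/2}-b^{13/2}\big)-\tfrac{11}2(ab)^{3/2}\big(a^{7/2}-b^{7/2}\big)\\
&\geq\tfrac1{26}\big(a^{13/2}-b^{13/2}\big).
\end{align*}
Indeed, we can assume $a=1/b=\exp(t)$ by homogeneity, and $\sinh(7t/2)\leq\frac7{13}\sinh(13t/2)$ for $t\geq0$. As $\dv e$ is odd under the exchange of $a$ and $b$, it has the sign of $\chi:=(a^2-b^2)/|x|^2$, and $\ell|\dv e|$ is bounded below by a positive multiple of $|\chi|$. For a small $c_1>0$, the field $\zeta:=(1-c_1\chi^2)e$ satisfies Definition~\ref{defi_strict}.

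Next, we find a harmonic function in $A$, satisfying the Neumann condition, of the form
\[
w_0=|x|^\alpha f(t)\,\frac{x''_1}{|x''|},\qquad b=|x|\cos t,\quad0\leq t\leq\frac\pi4.
\]
We denote by $\langle\cdot\rangle$ the average on $[0,\pi/4]$ with weight $\sin^3t\cos^3t$, and we set $q:=3/\cos^2t$. By separation of variables, we can take $\alpha(\alpha+6)=\mu$, where
\[
\mu:=\min_f\frac{\langle f'^2+qf^2\rangle}{\langle f^2\rangle}.
\]
We have $3\leq q\leq6$ and $\langle q\rangle=\frac92$, so $\mu\leq\frac92$. For a lower bound, we write $f=f_0+f_1$ with $f_0=\langle f\rangle$. Reflecting $f$ across the Simons cone and using the Poincar\'e inequality on $\Sph^7$, we get $\langle f'^2\rangle\geq7\langle f_1^2\rangle$. Hence
\[
\big\langle f'^2+(q-\tfrac72)f^2\big\rangle\geq f_0^2-3|f_0|\langle f_1^2\rangle^{1/2}+\tfrac{13}2\langle f_1^2\rangle\geq0.
\]
Thus $\frac72\leq\mu\leq\frac92$, and so $\frac12<\alpha<0.68$.

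We apply the second part of Proposition~\ref{prop_robin} and then Proposition~\ref{prop_criterion}. We obtain a local minimizer $u$ with $\Sigma=\{0\}$, such that $|\nabla u|\geq C^{-1}|x|^{\alpha-1}$ near $0$ on the image by $\Psi$ of an open cone. Since $26(1-\alpha)>8$, we have $|\nabla u|^2\notin L^{13}_\loc$.
\end{proof}

\begin{rmk}
The dimension $n_0$ is not explicit, because Section~\ref{section_cone} argues by compactness. Our results say nothing about the dimensions $n\leq7$. The examples are local minimizers, which is the setting of~\cite{LM}, and we do not realize them as solutions of the global problem for a given body $\Omega$.
\end{rmk}

\begin{appendices}

\section{A Robin problem near a cone}\label{appendix}

\begin{prop}\label{prop_robin}
Every critical cone $(A,v)$ has a tangent Robin solution $(\Psi,U)$. Assume moreover that $v=0$, and let $w_0\in C^\infty(A\cup\Gamma)$ be harmonic and homogeneous of degree $\alpha\in(\frac12,1)$, with $\partial_\nu w_0=0$. Then we can arrange that, for some $c>0$,
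\[
\nabla(U\circ\Psi)=c\nabla w_0+o(|x|^{\alpha-1})\quad\text{in }A.
\]
\end{prop}

\begin{proof}
In the first case, we set $w_0:=0$ and $I:=(0,\frac12)$. In the second case, we set $I:=(\alpha-\frac12,\min\{2\alpha-1,\frac12\})$. We will choose a weight $\beta\in I$.

We fix $k:=n+5$. The coordinates $(-\log|x|,x/|x|)$ identify $A\cap B(0,1)$ and $\Gamma\cap B(0,1)$ with half-cylinders. We denote by $H^l_\lambda$ the space of functions $w$ such that $|x|^{-\lambda}w$ belongs to the Sobolev space $H^l$ of the half-cylinder. We set
\begin{align*}
\mathcal Y&:=H^k_{1+\beta}(\Gamma)\times H^k_{\frac12+\beta}(A),\\
\mathcal Z&:=H^{k-2}_{-\frac32+\beta}(A)\times H^{k-\frac32}_{-\frac12+\beta}(\Gamma)\times H^{k-2}_{-1+\beta}(\Gamma).
\end{align*}

\emph{The nonlinear map.} Given $(\phi,w)\in\mathcal Y$, we extend $\phi\nu$ by a bounded linear operator to a vector field $X\in H^k_{1+\beta}$ on the punctured unit ball. When $\phi$ is small, $\Psi_1:=\mathrm{id}+X$ is a diffeomorphism onto its image. Given $\tau\in\R$, we define $\tilde v$ on $\Psi_1(A)$ by
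\[
\tilde v\circ\Psi_1:=v+X\cdot\nabla v+\tau w_0+w.
\]
Let $\nu'$ and $H'$ be the normal and the mean curvature of $\Psi_1(\Gamma)$. We define $\mathcal N(\tau,\phi,w)$ as the pull-back by $\Psi_1$ of
\[
\Big(\Delta\tilde v,\quad\partial_{\nu'}\tilde v+\tau(1+\tau\tilde v),\quad|\nabla\tilde v|^2+(1+\tau\tilde v)^2(H'-2\tau^2)+\tau^2\Big).
\]
After multiplication by $|x|^{3/2}$, $|x|^{1/2}$ and $|x|$ respectively, these expressions are smooth functions of $x/|x|$, of $\tau|x|^{1/2}$, and of the scale-invariant derivatives of $X$, $w$ and $\tau w_0$. By (\ref{eq_cone}), they vanish when $(\tau,\phi,w)=0$. The terms of first order in $\tau w_0$ vanish by the assumptions on $w_0$. Since $\beta\in I$ and the weighted Sobolev spaces of weight $\beta>0$ involved here are algebras, $\mathcal N$ is a $C^1$ map from a neighborhood of $0$ in $\R\times\mathcal Y$ to $\mathcal Z$. Its differential at $0$ with respect to $(\phi,w)$ is
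\[
L(\phi,w)=\Big(\Delta w,\quad\partial_\nu w-\dv_\Gamma(\phi\nabla v),\quad-\Delta_\Gamma\phi+c_0\phi+2\nabla v\cdot\nabla w\Big),
\]
where $c_0:=\partial_\nu|\nabla v|^2-|\nabla_\Gamma\nu|^2$ is $(-2)$-homogeneous.

\emph{A right inverse.} For $z\in\mathbf C$, the action of $L$ on pairs which are homogeneous of degrees $(1+z,\frac12+z)$ defines an operator
\[
L(z)\colon H^k(\partial D)\times H^k(D)\to H^{k-2}(D)\times H^{k-\frac32}(\partial D)\times H^{k-2}(\partial D),
\]
which depends polynomially on $z$. Let $z=\beta+i\rho$ with $0\leq\beta\leq1$. For $|\rho|\geq1$, we equip each $H^l$ with the norm $\|\cdot\|_{H^l}+|\rho|^l\|\cdot\|_{L^2}$. The decoupled operator
\[
(\phi,w)\mapsto\big((\Delta_D-\rho^2)w,\ \partial_\nu w,\ (\rho^2-\Delta_{\partial D})\phi\big)
\]
is then an isomorphism with uniformly bounded inverse. This is the standard estimate with a parameter for the Neumann problem and for the Laplacian of a closed manifold~\cite{AV}. All the other terms of $L(z)$ gain at least half a derivative, so they are compact and have norm $O(|\rho|^{-1/2})$.

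Thus $L(z)$ is Fredholm for all $z$, and uniformly invertible in the strip $0\leq\mathrm{Re}\,z\leq1$ for large $|\rho|$. By the analytic Fredholm theorem, it is invertible at all but finitely many points of this strip. We choose $\beta\in I$ different from their real parts. By Plancherel's theorem, $L$ is an isomorphism between the analogues of $\mathcal Y$ and $\mathcal Z$ on the full cylinders. Extending the data from the half-cylinders and restricting the solution, we obtain a bounded right inverse of $L\colon\mathcal Y\to\mathcal Z$.

\emph{Conclusion.} By the implicit function theorem, there exist a small $\tau>0$ and a small $(\phi,w)\in\mathcal Y$ such that $\mathcal N(\tau,\phi,w)=0$. We extend $w$ to the punctured ball in the same weighted space, and we extend $w_0$ homogeneously. We set
\[
\Psi(x):=\tau^2\Psi_1(\tau^{-2}x),\qquad U(x):=1+\tau\tilde v(\tau^{-2}x).
\]
The equation $\mathcal N=0$ says exactly that $U$ is harmonic in $\Psi(A)$ and satisfies (\ref{eq_robin}). By the Sobolev embedding, $|\nabla^iX|\leq C|x|^{1+\beta-i}$ and $|\nabla^iw|\leq C|x|^{\frac12+\beta-i}$ for $i\leq3$. Since $\tau v(\tau^{-2}x)=v(x)$, this gives (\ref{eq_tangent}). The last assertion follows from $\frac12+\beta>\alpha$, with $c=\tau^{2-2\alpha}$.
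\end{proof}

\end{appendices}

\end{document}
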